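\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\newcommand{\LS}{{\cal L}_n}

\begin{document}
\title{Concentration of measure for random Latin squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{2020 {\em Mathematics Subject Classification}: Primary 60E15; Secondary 60C05, 05B15.}
\footnotetext{{\em Keywords}: Large deviations, size biased couplings, Latin squares, permanents.}}

\begin{abstract}
Let $L$ be a uniformly chosen Latin square of order $n$, and for an array $a$ with entries in $[0,1]$ let $Y=\sum_{i,j}a_{ijL(i,j)}$ have mean $\mu$ and variance $\sigma^2$. We show that
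$$
P\left(\frac{Y-\mu}{\sigma}\ge t\right)\le \exp\left(-\frac{t^2}{2(A+Bt)}\right)\quad\mbox{for all $t>0$,}
$$
where $A=C(1+n^{39/20}/\sigma^2)$, $B=C/\sigma$ and $C$ is universal. The proof applies size biased couplings to one row at a time. This is possible because, as we prove, the uniform distribution is within relative entropy $O(n^{19/20})$ of the process that adds rows uniformly one after another. Applications include the conjecture of Linial and Luria on the discrepancy of random Latin squares, the conjecture of Cavenagh, Greenhill and Wanless that two rows differ by an asymptotically uniform derangement, and the number of Latin squares to within a factor of $e^{o(n)}$.
\end{abstract}

\section{Introduction}
To size bias a sum of indicators one selects a summand at random and conditions it to equal one; see \cite{golrinott}. Ghosh and Goldstein \cite{gg} showed that if this can be done while changing the sum by a bounded amount, then the sum obeys a Bernstein type tail bound, however its terms depend on each other. Their hypotheses were weakened in \cite{ab}, and again by Cook, Goldstein and Johnson \cite{cgj}, who treated sums over the edges of a random regular graph. For Hoeffding's statistic $\sum_i a_{i\pi(i)}$, with $\pi$ a uniform permutation, a bound of the same type had been obtained by Chatterjee \cite{cha} using exchangeable pairs. These methods are meant for random structures that are not built from independent choices. In each of the examples just named, however, an indicator can usually be forced to equal one by a small alteration of the structure.

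Latin squares, the two dimensional analogue of permutations, are a basic case in which no such alteration is at hand. A Latin square of order $n$ is an $n\times n$ array $L$ in which each of the symbols $1,\ldots,n$ appears once in every row and once in every column. The usual ways of changing one of its entries follow cycles whose length may be of order $n$. The standard approach to concentration is instead a comparison with Latin rectangles, which goes back to McKay and Wanless \cite{mw} and was developed in \cite{ks} and \cite{kss}. The classical bounds on permanents determine the number of completions of a rectangle only up to a factor of $\exp(O(n\log^2n))$, and this factor multiplies every probability so obtained. For a typical count, the comparison therefore says nothing until the deviation reaches about $\sqrt n\log n$ standard deviations. The same factor separates the classical upper and lower bounds on the number of Latin squares, see Chapter 17 of \cite{vlw}.

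Let $\LS$ be the set of Latin squares of order $n$. Our main result concerns the analogue of Hoeffding's statistic for a uniform element of $\LS$.

\begin{theorem}\label{thm:main}
Let $L$ be uniform over $\LS$, let $a_{ijk}\in[0,1]$ for $1\le i,j,k\le n$, and let $Y=\sum_{i,j}a_{ijL(i,j)}$ have mean $\mu$ and variance $\sigma^2>0$. There is a universal constant $C$ such that, for all $t>0$ and either sign,
\begin{equation}\label{a}
P\left(\pm\frac{Y-\mu}{\sigma}\ge t\right)\le\exp\left(-\frac{t^2}{2(A+Bt)}\right),\quad\mbox{where $A=C\left(1+\frac{n^{39/20}}{\sigma^2}\right)$ and $B=\frac C\sigma$,}
\end{equation}
and
\begin{equation}\label{b}
P\left(\pm\frac{Y-\mu}{\sigma}\ge t\right)\le\exp\left(Cn^{19/20}-\frac{t^2}{2(C+Bt)}\right).
\end{equation}
In addition,
\begin{equation}\label{c}
P(Y\ge t)\le (C\mu/t)^{t/C}\quad\mbox{for all $t>0$.}
\end{equation}
\end{theorem}

As $Y$ has $n^2$ terms, $\sigma^2$ is typically of order $n^2$; the exact value is given in (\ref{var}). In that case $A$ is bounded and (\ref{a}) is a subgaussian bound over the entire range of $Y$. Inequality (\ref{b}) has the true variance for every array, at the cost of a prefactor. We have not been able to remove this prefactor when $\sigma^2$ is much smaller than $n^{39/20}$, but it is $e^{o(n)}$, and so costs nothing in a union bound over exponentially many arrays. Inequality (\ref{c}) is included to handle very small means, and we claim no novelty for it. It follows from a bound on the probability of containing a given set of entries, of the type developed in \cite{dkks}, \cite{aw} and \cite{am}.

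Theorem \ref{thm:main} and the estimate underlying it have the following consequences.

\begin{theorem}\label{thm:app}
Let $L$ be uniform over $\LS$.
\begin{enumerate}
\item[(i)] There is a universal $C$ such that with probability $1-O(1/n)$, for all $I_1,I_2,I_3\subset\{1,\ldots,n\}$,
$$
\left|\#\{(i,j)\in I_1\times I_2:L(i,j)\in I_3\}-\frac{|I_1||I_2||I_3|}{n}\right|\le C\sqrt{|I_1||I_2||I_3|}.
$$
\item[(ii)] The total variation distance between the permutation $L(1,j)\mapsto L(2,j)$ and a uniform derangement is $O(n^{-1/200})$.
\item[(iii)] The number of Latin squares satisfies
$$
|\LS|=\left(\frac{n}{e^2}\right)^{n^2}(2\pi n)^{3n/2}\exp\left(-\frac n2+O(n^{19/20})\right).
$$
\end{enumerate}
\end{theorem}

Part (i) was conjectured by Linial and Luria \cite{ll}. The best earlier bound we know of is $O(\sqrt{|I_1||I_2||I_3|}\log n+n\log^2n)$, due to Kwan and Sudakov \cite{ks}. Part (ii) was conjectured by Cavenagh, Greenhill and Wanless \cite{cgw}, following a suggestion of Cameron. They compared the probabilities of neighboring cycle types up to constant factors, and the related question of the parities of the rows is treated in \cite{kps}. Part (iii) agrees, to within the stated error, with the asymptotic formula conjectured by Timashev \cite{tim}.

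The proofs compare $L$ with the process that chooses each row uniformly among those compatible with the earlier ones. In that process a row is a uniform perfect matching of a regular bipartite graph, and while the graph is nearly complete the matching has a size bias coupling of bounded expected size. The cost of the comparison is governed by the permanents of these graphs, and the factor $\exp(O(n\log^2n))$ comes from bounding them in the worst case. We reveal the rows in random order instead. The last $d$ rows then form an expander when $d$ is large, whatever the square, and they are close in entropy to $d$ independent permutations when $d$ is small. In both cases the permanent can be found with enough accuracy.

Theorem \ref{thm:main} is proved in Section \ref{sec:main}, using the couplings constructed in Section \ref{sec:construction} and the estimates for permanents in Section \ref{sec:per}. The three parts of Theorem \ref{thm:app} are proved in Section \ref{sec:app}.

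\section{Proof of the main result}\label{sec:main}
The letters $C$ and $c$ denote positive universal constants whose values may change from line to line. We assume throughout that $n$ is sufficiently large; for bounded $n$, Theorem \ref{thm:main} follows from Hoeffding's lemma and Markov's inequality. For arrays, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are the entrywise inner product and Euclidean norm, and $|\cdot|_\infty$ is the largest absolute entry. The operator norm of a matrix is $\|\cdot\|$, and a {\em line} is a row or a column. We write $H$ for entropy and $D(\cdot\|\cdot)$ for relative entropy, and use repeatedly that
\begin{equation}\label{gibbs}
E_\nu F\le D(\nu\|\nu_0)+\log E_{\nu_0}e^F,\quad\mbox{with equality when $d\nu\propto e^Fd\nu_0$.}
\end{equation}

Encode row $i$ of a Latin square by the permutation matrix $R_i$, whose $(j,k)$ entry is one when $L(i,j)=k$. If $J$ is the matrix with all entries $1/n$, then $\sum_iR_i=nJ$. For an array $a$ with slices $a_i=(a_{ijk})_{j,k}$, put
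$$
S(a)=\sum_{i=1}^n\langle a_i,R_i-J\rangle,
$$
so that $Y-\mu=S(a)$. For a law $\nu$ on $\LS$, let $D(\nu)=\log|\LS|-H(\nu)$ be its relative entropy with respect to the uniform law.

We measure the size of an $n\times n$ matrix $r$ by the even, convex function
$$
\psi(r)=\sum_{j,k}\frac{r_{jk}^2}{1/n+|r_{jk}|}.
$$
Since $\psi(2r)\le4\psi(r)$, we have $\psi(r+r')\le2\psi(r)+2\psi(r')$. Treating the cases $|r_{jk}|\le1/n$ and $|r_{jk}|>1/n$ separately gives
\begin{equation}\label{young}
\langle\theta,r\rangle\le|\theta|^2/n+2\psi(r)\quad\mbox{when $|\theta|_\infty\le1$.}
\end{equation}
For a zero-one matrix $G$, let $U_G$ be the uniform law on the $\per G$ permutation matrices lying entrywise below $G$. The following lemma is obtained from a size bias coupling in Section \ref{sec:matching}.

\begin{lemma}\label{lem:match}
Suppose that $G$ is $n\times n$ and has at most $n/40$ zeros in each line, and let $p$ be the mean of $U_G$. Then every law $Q$ on the support of $U_G$, with mean $q$, satisfies $\psi(q-p)\le CD(Q\|U_G)$.
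\end{lemma}

Now let $L$ have an arbitrary law $\nu$ on $\LS$, and reveal its rows in the order given by an independent uniform permutation $\pi$. Let $G_d=\sum_{k>n-d}R_{\pi(k)}$ be the sum of the last $d$ rows. This is a zero-one matrix with line sums $d$, and it is determined by the first $n-d$ rows. Let $Q_k$ be the conditional law of $R_{\pi(k)}$ given $\pi$ and $R_{\pi(1)},\ldots,R_{\pi(k-1)}$, and set
$$
\kappa_k(\nu)=ED(Q_k\|U_{G_{n-k+1}}).
$$
By the chain rule for entropy,
\begin{equation}\label{chain}
\sum_{k=1}^n\kappa_k(\nu)=\sum_{d=1}^nE\log\per G_d-H(\nu).
\end{equation}
Define $\Delta$ to be the smallest number such that
\begin{equation}\label{Delta}
\sum_{k=1}^n\kappa_k(\nu)\le2D(\nu)+\Delta\quad\mbox{for all laws $\nu$ on $\LS$.}
\end{equation}
Taking $\nu$ uniform shows that $\Delta\ge0$. The central estimate of the paper, proved in Section \ref{sec:per}, is the following.

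\begin{proposition}\label{prop:Delta}
$\Delta\le Cn^{19/20}$.
\end{proposition}

The next lemma does not rely on Proposition \ref{prop:Delta}, and will be used in its proof.

\begin{lemma}\label{lem:laplace}
For $L$ uniform, $\log Ee^{S(\theta)}\le C|\theta|^2/n+\Delta$ for all arrays $\theta$ with $|\theta|_\infty\le c$.
\end{lemma}

\begin{proof}
Fix a law $\nu$ and let $r_i=E_\nu R_i-J$, so that $\sum_ir_i=0$. Take $k\le n/40$ and $d=n-k+1$, and let $q$ and $p$ be the means of $Q_k$ and $U_{G_d}$. Lemma \ref{lem:match} gives $E\psi(q-p)\le C\kappa_k(\nu)$.

Given $\pi(1),\ldots,\pi(k-1)$ and the corresponding rows, the index $\pi(k)$ is uniform over the remaining $d$ indices, independently of $L$. Under this conditioning $p$ is constant and $q$ has mean $G_d/d$. Jensen's inequality yields $E\psi(G_d/d-p)\le C\kappa_k(\nu)$, and therefore $E\psi(q-G_d/d)\le C\kappa_k(\nu)$. Next,
$$
E\left(q-\frac{G_d}{d}\,\Big|\,\pi(k)=i\right)=r_i-\frac1d\left(r_i-\frac{d-1}{n-1}r_i\right)=\frac{n(d-1)}{d(n-1)}\,r_i.
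$$
The last coefficient is at least $1/2$, so another use of Jensen's inequality gives $n^{-1}\sum_i\psi(r_i)\le C\kappa_k(\nu)$. Sum over $k\le n/40$ and apply (\ref{Delta}) and (\ref{young}). For a universal $C_0$ we obtain
$$
E_\nu S(a)\le|a|^2/n+C_0(D(\nu)+\Delta)\quad\mbox{whenever $|a|_\infty\le1$.}
$$
Now take $a=C_0\theta$ and the law $\nu$ giving equality in (\ref{gibbs}) for $F=S(\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The array $(R_i-J)_i$ lies in the space of arrays whose sums in each of the three coordinate directions vanish. Hence $S(a)=S(\tilde a)$, where $\tilde a$ is the orthogonal projection of $a$ on this space. Each entry of $\tilde a$ is a sum of four averages of entries of $a$ minus four others, so $|\tilde a|_\infty\le4$. The space has dimension $(n-1)^3$, and the permutations of rows, columns and symbols act on it irreducibly. The covariance of $(R_i-J)_i$ commutes with this action, so it is a multiple of the identity on the space. Its trace is $n(n-1)$, and thus
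\begin{equation}\label{var}
\sigma^2=\frac{n}{(n-1)^2}|\tilde a|^2.
\end{equation}
To prove (\ref{a}) and (\ref{b}) we may therefore replace $a$ by $\pm\tilde a/4$, and bound the upper tail of $S(a)$ assuming $|a|_\infty\le1$ and $|a|^2/n\le\sigma^2$.

Fix $x>0$ with $P(S(a)\ge x)>0$, and let $\nu$ be the uniform law conditioned on this event. Then $D=D(\nu)$ equals $-\log P(S(a)\ge x)$. By (\ref{gibbs}) and Lemma \ref{lem:laplace},
$$
sx\le D+Cs^2\sigma^2+\Delta\quad\mbox{for all $0<s\le c$.}
$$
Optimizing over $s$,
\begin{equation}\label{first}
D+\Delta\ge\frac{cx^2}{\sigma^2+x}.
\end{equation}
With Proposition \ref{prop:Delta} this proves (\ref{b}). It also proves (\ref{a}) when $D\ge\Delta$.

For the case $D<\Delta$ we first bound the contributions $M_i=\langle a_i,R_i-J\rangle$ of the individual rows, which satisfy $|M_i|\le2n$. Let $\delta$ be a small constant, and let $u_1,\ldots,u_n$ be independent of each other and of $L$, each distributed as $\delta$ times the average of $n$ independent uniform signs. Then
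$$
E(e^{u_iM_i}|L)=\cosh^n(\delta M_i/n)\ge e^{\delta^2M_i^2/(4n)},\quad\mbox{and}\quad Ee^{su_i^2}\le e^{2s\delta^2/n}\quad\mbox{for $0\le s\le n/(4\delta^2)$.}
$$
Apply Lemma \ref{lem:laplace} to the array with slices $u_ia_i$ and average over $u$. As $|a_i|^2/n\le n$, for $L$ uniform we find
$$
\log E\exp\left(\frac{\delta^2}{4n}\sum_iM_i^2\right)\le\frac{C|a|^2}{n^2}+\Delta.
$$
So by (\ref{gibbs}), when $D<\Delta$,
\begin{equation}\label{rows}
E_\nu\sum_i\langle a_i,R_i-J\rangle^2\le C(\sigma^2+n\Delta).
\end{equation}
The same bound holds after any permutation of the slices $a_i$.

List the rows of $L$ in lexicographic order as $R_{(1)},\ldots,R_{(n)}$, and let $\Pi$ be the permutation matrix with $\Pi_{ih}=1$ when $R_i=R_{(h)}$. Under the uniform law, $\Pi$ is uniform and independent of the list. Let $q$ be the conditional mean of $\Pi$ given the list, under $\nu$. Lemma \ref{lem:match} for the matrix of all ones, together with the chain rule, gives $E_\nu\psi(q-J)\le CD$. The matrix $M$ with entries $M_{ih}=\langle a_i,R_{(h)}-J\rangle$ is a function of the list and has zero row sums. By the Cauchy--Schwarz inequality,
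$$
x\le E_\nu S(a)=E_\nu\langle q-J,M\rangle\le\left(E_\nu\psi(q-J)\right)^{1/2}\Big(E_\nu\sum_{i,h}(q_{ih}+2/n)M_{ih}^2\Big)^{1/2}.
$$
In the last factor, the terms containing $q_{ih}$ give the left side of (\ref{rows}). The other terms give twice its average over the $n$ cyclic shifts of the slices. Hence $D\ge cx^2/(\sigma^2+n\Delta)$, and Proposition \ref{prop:Delta} completes the proof of (\ref{a}).

For (\ref{c}) return to the original array $a$. Divide the rows into at most 20 groups of size at most $n/10$, and likewise the columns. This writes $Y$ as a sum of at most 400 block sums $Y_l$, with means $\mu_l$. Lemma \ref{lem:spread} below shows that any $m$ prescribed entries in one block are all present with probability at most $(25/n)^m$. Expanding $e^{sY_l}$ as a polynomial in the indicators of the entries, for $s\ge0$ we get
$$
Ee^{sY_l}\le\prod\left(1+\frac{25}{n}(e^{sa_{ijk}}-1)\right)\le\exp(25\mu_le^s),
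$$
the product being over the triples in the block. H\"older's inequality gives $Ee^{sY/400}\le\exp(25\mu e^s/400)$. For $t\ge25\mu$, the choice $e^s=t/(25\mu)$ yields $P(Y\ge t)\le(25e\mu/t)^{t/400}$, and for smaller $t$ there is nothing to prove.
\end{proof}

\section{Construction of size bias couplings}\label{sec:construction}
For a collection of indicators, the size biased distribution in coordinate $e$ is the conditional distribution given that the indicator at $e$ equals one. We construct a coupling to this distribution for a single row, and then consider the cruder operation of changing one entry in a whole square.

\subsection{Perfect matchings}\label{sec:matching}
Say that an $m\times m$ matrix $w$ with entries in $[0,1]$ has {\em deficiency} at most $h$ if the numbers $1-w_{jk}$ sum to at most $h$ along every line. When $h<m/2$, Hall's theorem shows that $\per w>0$. We may then choose a permutation $\phi$ with probability proportional to its weight $\prod_jw_{j\phi(j)}$, and we call it, or its matrix, the {\em random matching} of $w$.

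\begin{lemma}\label{lem:line}
If $w$ has deficiency at most $h<m/2$, then $P(\phi(j)=k)\le1/(m-2h)$ for all $j$ and $k$. If $w^*$ is obtained from $w$ by replacing one line with ones, then
$$
1-\frac{h}{m-2h}\le\frac{\per w}{\per w^*}\le1,
$$
and the laws of the partner of that line in the random matchings of $w$ and $w^*$ are within $h/(m-2h)$ in total variation.
\end{lemma}

\begin{proof}
Suppose $\phi(j)=k$. Exchanging the values of $\phi$ at $j$ and $j'$ multiplies its weight by at least $w_{j\phi(j')}w_{j'k}\ge w_{j\phi(j')}+w_{j'k}-1$. The sum of these factors over all $j'$ is at least $m-2h$. The resulting permutation determines both $j'$ and $\phi$, and the first claim follows.

Say column $k$ is replaced, and let $z$ be the law of its partner under $w^*$. By the first claim $z_j\le1/(m-2h)$. The ratio of the permanents is $\sum_jz_jw_{jk}\ge1-h/(m-2h)$. The law of the partner under $w$ is proportional to $z_jw_{jk}$, so it arises from $z$ by conditioning on an event of this probability.
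\end{proof}

The induction on minors in the next proof is similar to that of Barvinok \cite{bar}. The coupling it produces is not bounded by a constant, but its expected size is.

\begin{lemma}\label{lem:coupling}
Let $R$ be the random matching of an $n\times n$ matrix $w$ of deficiency at most $n/20$. For each coordinate $e$ with $ER_e>0$, there is a coupling of $R$ to a matrix $R^e$, having the $R$ size biased distribution in coordinate $e$, such that $E\sum_f|R^e_f-R_f|\le5$.
\end{lemma}

\begin{proof}
Call two $m\times m$ submatrices of $w$ adjacent if one is obtained from the other by exchanging a single line for another. Regard their random matchings as $n\times n$ matrices. Let $\delta_m$ be the least number such that the matchings of any two adjacent submatrices can be coupled to differ in at most $\delta_m$ entries on average. Trivially $\delta_m\le2n$.

Let $m\ge n/2$. Replacing the exceptional line by ones turns two adjacent submatrices into the same matrix. By Lemma \ref{lem:line}, the partners of the two exceptional lines can thus be coupled to agree with probability at least $1-2/8$. Remove these lines and their partners. If the partners agree, the remaining submatrices coincide and we use the same matching for both. Otherwise the remaining submatrices are adjacent. Therefore $\delta_m\le2+\delta_{m-1}/4$ for $m\ge n/2$, and $\delta_{n-1}\le3$.

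Let $e=(j,k)$. Given that $R$ matches $j$ to $k'$, the rest of $R$ is the random matching of the submatrix omitting row $j$ and column $k'$. The rest of $R^e$ is that of the submatrix omitting row $j$ and column $k$. These submatrices are equal or adjacent, which gives the bound $2+\delta_{n-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:match}]
In the setting of Lemma \ref{lem:coupling},
$$
\sum_f|\Cov(R_e,R_f)|=ER_e\sum_f|ER^e_f-ER_f|\le C/n,
$$
so $\Var\langle\theta,R\rangle\le C|\theta|^2/n$ for all $\theta$. If $|\theta|_\infty\le1/80$ and $s\in[0,1]$, then tilting $U_G$ by $e^{s\langle\theta,R\rangle}$ gives the random matching of $w_{jk}=G_{jk}\exp(s\theta_{jk}-1/80)$, which has deficiency at most $n/20$. The variance of $\langle\theta,R\rangle$ under the tilted law is the second derivative in $s$ of the logarithm of its moment generating function. Integrating twice,
$$
\log E_{U_G}e^{\langle\theta,R-p\rangle}\le C|\theta|^2/n.
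$$
Let $r=q-p$ and $\theta_{jk}=\delta r_{jk}/(1/n+|r_{jk}|)$. Then $|\theta|_\infty\le\delta$, $\langle\theta,r\rangle=\delta\psi(r)$ and $|\theta|^2/n\le\delta^2\psi(r)$. The claim follows from (\ref{gibbs}) on taking $\delta$ to be a small constant.
\end{proof}

\subsection{Latin squares}
Bounds of the following form appear in \cite{aw} and \cite{am}. We give a proof for completeness, using the cycle joining operation of \cite{cgw} and a switching of the kind used in \cite{jm}. In this subsection $c$ denotes a column.

\begin{lemma}\label{lem:spread}
Let ${\cal P}$ be a set of triples $(i,j,k)$ involving at most $n/10$ rows and at most $n/10$ columns. For $L$ uniform, the probability that $L(i,j)=k$ for all $(i,j,k)\in{\cal P}$ is at most $(25/n)^{|{\cal P}|}$.
\end{lemma}

\begin{proof}
Fix $(r,c,s)\in{\cal P}$. Let ${\cal M}'$ be the set of squares containing ${\cal P}$, which we may assume nonempty, and ${\cal M}$ the set of those containing the other triples of ${\cal P}$. By induction it suffices to show $|{\cal M}'|\le25|{\cal M}|/n$. Call a row or column {\em free} if it does not occur in ${\cal P}$. Apart from the cell $(r,c)$, we only alter cells in a free row or a free column.

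The cells of two rows, viewed as edges between columns and symbols, form disjoint {\em row cycles}. To {\em flip} one is to exchange the two entries in each of its columns, and the result is again a Latin square. Column cycles and their flips are defined in the same way.

Consider triples $(L,r_1,r_2)$ with $L\in{\cal M}'$ and $r_1\ne r_2$ free rows, and define $s'$, $c_1$ and $c_2$ by
$$
s'=L(r_1,c)=L(r,c_1)\quad\mbox{and}\quad s=L(r_2,c_2).
$$
Row cycles will always refer to $r_1,r_2$. Call the triple {\em good} if $c_1$ and $c_2$ are free and $c$ and $c_2$ are on the same row cycle.

We first show that there are at most $2n|{\cal M}|$ good triples. For a good triple, the row cycle through $c$ contains a path from $s'$ to $s$ which avoids $c$ and $c_2$, begins in row $r_2$ and ends in row $r_1$. Exchange the entries of $r_1$ and $r_2$ in the columns of this path. Then interchange the symbols $s$ and $s'$ in the four cells $(r_1,c)$, $(r_2,c_2)$, $(r,c)$ and $(r,c_1)$. Every row of the resulting array $L^*$ is a permutation, and if $c_1=c_2$ then $L'=L^*$ is a Latin square. Otherwise the only faults are that column $c_1$ has $s$ twice and lacks $s'$, while column $c_2$ has $s'$ twice and lacks $s$. In the 2-regular graph on rows and symbols formed by these two columns, start from $s$ along the cell $(r,c_1)$. The walk enters symbols through column $c_2$ until it meets $s'$, so it reaches $s'$ before returning to $s$. Exchanging the entries of $c_1$ and $c_2$ in the rows of this path gives a Latin square $L'$.

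In either case $L'\in{\cal M}$, with $L'(r,c)=s'$ and $L'(r_1,c)=L'(r,c_2)=s$. So $L'$ determines $s'$, $r_1$ and $c_2$. Given also $c_1$, we can retrace the second path and recover $L^*$. Then $r_2$ is one of at most two rows of $L^*$ having $s'$ in column $c_2$, and given $r_2$ we recover $L$. This proves the bound $2n|{\cal M}|$.

Call a triple {\em eligible} if $c_2$ is free, the row cycle through $c$ contains a free column, and both $L(r_1,c)$ and $L(r_2,c)$ lie in free columns of row $r$. The second condition holds whenever $s'$ lies in a free column of row $r_2$. For each $L\in{\cal M}'$ we may choose $r_1$ in at least $8n/10$ ways, and then $r_2$ in at least $6n/10-1\ge n/2$ ways. So there are at least $2n^2|{\cal M}'|/5$ eligible triples, and it remains to show that they outnumber the good ones by a factor of at most 5.

In an eligible triple that is not good, $c$ and $c_2$ lie on distinct row cycles, having $f\ge1$ and $f'\ge1$ free columns respectively. Choose a free column $c_3$ of the first and $c_4$ of the second uniformly at random. If $r_1$ and $r_2$ lie on the same column cycle of $c_3,c_4$, flip the row cycle through $c$. This composes the permutation of rows defined by $c_3,c_4$ with the transposition of $r_1$ and $r_2$, and so separates them, while preserving eligibility and $c_2$. Now flip the column cycle through $r_1$. Row $r_2$ is unchanged and two entries of row $r_1$ are exchanged, so the two row cycles merge. Row $r$ changes only in free columns, and the new triple is good.

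Fix a good triple, with $F$ free columns on its row cycle through $c$. For each pair $(c_3,c_4)$ it arises in this way from at most two eligible triples, each time with probability $1/(f(F-f))$. The two original cycles are arcs of the merged one, ending at $c_3$ and $c_4$. Hence $c_3$ is among the first $f$ free columns from $c$ onward, $c_4$ is among the first $F-f$ from $c_2$ onward, and given $f$ either one determines the other. Counting also the good triple itself, the total mass it receives is at most
$$
1+2\sum_{f=1}^{F-1}\frac{\min(f,F-f)}{f(F-f)}\le5.
$$
Thus $2n^2|{\cal M}'|/5\le10n|{\cal M}|$, as required.
\end{proof}

\section{Estimates for permanents}\label{sec:per}
In this section we prove Proposition \ref{prop:Delta}. With $0^0=1$, let
$$
\beta_d=n\log\frac{(d-1)^{d-1}}{d^{d-2}},\qquad b_d=\beta_d+\frac12\log\frac{2\pi n}{e}\qquad\mbox{and}\qquad b=\sum_{d=1}^nb_d.
$$
The theorems of Schrijver \cite{sch} and Br\`egman \cite{bre} state that an $n\times n$ zero-one matrix $G$ with line sums $d$ satisfies
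\begin{equation}\label{SB}
\beta_d\le\log\per G\le\frac nd\log d!.
\end{equation}
We also note that $\beta_d\ge n\log d-n$, and that by Stirling's formula
\begin{equation}\label{bd}
b_d=\log\frac{d^nn!}{n^n}+\frac12\left(\frac nd-1\right)+O\left(\frac n{d^2}\right),\quad\mbox{while}\quad\left|\frac Gd-J\right|^2=\frac nd-1.
\end{equation}

\subsection{Matrices with a large spectral gap}
The following lemma is a quantitative form of the approximation studied by McCullagh \cite{mcc}, whose upper bound remains useful for sparse matrices. Gaussian representations of permanents, combined with centering, were used by Han and Niles-Weed \cite{hnw}.

\begin{lemma}\label{lem:per}
Let $K$ be an $n\times n$ doubly stochastic matrix with $\|K-J\|\le\lambda$, where $n^{-1/2}\le\lambda\le c$. Put $s=|K-J|^2$ and $\eta=n\lambda^3$. Then
$$
\log\left(\frac{n^n}{n!}\per K\right)\le\frac s2+C\eta,\quad\mbox{and if $\eta\le c$, also}\quad\log\left(\frac{n^n}{n!}\per K\right)\ge\frac s2-C\sqrt\eta.
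$$
\end{lemma}

\begin{proof}
Take a singular value decomposition $K-J=\sum_{l=1}^{n-1}s_lu_lv_l^T$, where $(u_l)$ and $(v_l)$ are real orthonormal bases of the vectors with zero sum. Then $0\le s_l\le\lambda$ and $s=\sum_ls_l^2\le n\lambda^2$. Let $g_0,\ldots,g_{n-1}$ be independent standard complex Gaussian variables, so $E|g_l|^2=1$, and put
$$
x^0=\sum_{l\ge1}\sqrt{s_l}\,g_lu_l\quad\mbox{and}\quad y^0=\sum_{l\ge1}\sqrt{s_l}\,g_lv_l.
$$
Wick's formula gives
$$
\per K=E\prod_j\left(\frac{g_0}{\sqrt n}+x^0_j\right)\prod_k\overline{\left(\frac{g_0}{\sqrt n}+y^0_k\right)}.
$$
Take out the factor $|g_0|^{2n}/n^n$ and absorb the phase of $g_0$ into the other $g_l$. As $|g_0|^2$ is exponential,
\begin{equation}\label{wick}
\frac{n^n}{n!}\per K=E\,\Phi(x)\overline{\Phi(y)},\quad\mbox{where}\quad\Phi(x)=\prod_j(1+x_j),\quad x=\sqrt\tau\,x^0,\quad y=\sqrt\tau\,y^0,
\end{equation}
and $\tau=n/\Gamma$ for an independent $\Gamma$ with the Gamma distribution of shape $n+1$.

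Since $\sum_jx_j=0$, the arithmetic-geometric mean inequality gives $|\Phi(x)|^2\le(1+|x^0|^2/\Gamma)^n$. The same bound holds for $y$, as $|y^0|=|x^0|$. Using $t^n/n!\le2^{-n}e^{2t}$, the contribution of $\tau>2$ to (\ref{wick}) is at most
\begin{equation}\label{smallgamma}
\int_0^{n/2}\frac{e^{-\gamma}}{n!}E(\gamma+|x^0|^2)^n\,d\gamma\le2^{-n}e^{n/2}(1-2\lambda)^{-n}\le e^{-n/10}\le\eta
\end{equation}
in absolute value.

Now fix $\tau\le2$. Let $w(z)=(1+z)e^{-z+z^2/2}$ and $W(x)=\prod_jw(x_j)$. Because the bases are real, $\sum_jx_j^2$ and $\sum_ky_k^2$ both equal $V=\sum_l\tau s_lg_l^2$. Hence $\Phi(x)=e^{-V/2}W(x)$ and $\Phi(y)=e^{-V/2}W(y)$, so that
\begin{equation}\label{tilt}
E\left(\Phi(x)\overline{\Phi(y)}\,\big|\,\tau\right)=Z\,\tilde E\,W(x)\overline{W(y)},\quad\mbox{where}\quad Z=E(e^{-\re V}|\tau)=\prod_l(1-\tau^2s_l^2)^{-1/2},
\end{equation}
and $\tilde E$ refers to the law tilted by $e^{-\re V}$. Note that
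\begin{equation}\label{Z}
0\le\log Z-\tau^2s/2\le C\eta.
\end{equation}
Under the tilted law the real and imaginary parts of the $g_l$ are independent centered Gaussians, with variances $1/(2(1\pm\tau s_l))$. So $x$ is the image of a standard real Gaussian vector $\xi$ under a linear map of norm at most $C\sqrt\lambda$. Moreover $|\tilde Eg_l^2|\le C\lambda$, whence $|\tilde Ex_j^2|\le C\lambda^2$.

Let $\chi:\mathbb C\to[0,1]$ be smooth, equal to one for $|z|\le1/4$ and to zero for $|z|\ge1/2$. Set
$$
f(z)=\chi(z)\log w(z)+(1-\chi(z))|z|^2\quad\mbox{and}\quad F=\sum_jf(x_j).
$$
As $\log|1+z|\le\re z+|z|^2/2$, we have $\log|w(z)|\le|z|^2$. Thus $|W(x)|\le e^{\re F}$ always, and $W(x)=e^F$ when $\max_j|x_j|\le1/4$. For all $z$,
$$
\left|f(z)-\frac{z^3}3+\frac{z^4}4-\frac{z^5}5\right|\le C|z|^6\quad\mbox{and}\quad|\nabla f(z)|\le C\min(|z|,|z|^2).
$$
The odd moments of $x_j$ vanish and $\tilde Ex_j^4=3(\tilde Ex_j^2)^2$, so the first bound gives $|\tilde EF|\le C\eta$. The second gives
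$$
|\nabla_\xi F|^2\le C\lambda N^2,\quad\mbox{where}\quad N^2=\sum_j\min(|x_j|,|x_j|^2)^2.
$$
Here $N$ is a $C\sqrt\lambda$-Lipschitz function of $\xi$, and $\tilde EN^4\le C(n\lambda^2)^2$.

We use the Maurey--Pisier inequality \cite{pis}. For a real, locally Lipschitz function $h$ of a standard Gaussian vector, it gives
\begin{equation}\label{MP}
Ee^{h-Eh}\le Ee^{2|\nabla h|^2}\quad\mbox{and}\quad E(h-Eh)^4\le CE|\nabla h|^4.
\end{equation}
If $t>0$ and $t\lambda$ is small, then $\tilde Ee^{tN^2}$ is finite, and (\ref{MP}) with $h=tN^2$ bounds it by $e^{t\tilde EN^2}(\tilde Ee^{tN^2})^{1/2}$. Hence $\tilde Ee^{tN^2}\le e^{2t\tilde EN^2}$. Taking $t=C\lambda$ and applying (\ref{MP}) to $4\re F$ yields
\begin{equation}\label{F}
\tilde Ee^{4\re F}\le e^{C\eta}.
\end{equation}
The same estimates hold for $y$, so (\ref{tilt}) is at most $\exp(\tau^2s/2+C\eta)$ in absolute value.

To average over $\tau$, let $\zeta=(1-\Gamma/n)_+$. Then $\tau^2\le1+6\zeta$ when $\tau\le2$, and $P(\zeta\ge t)\le e^{-nt^2/2}$ for $t>0$. Since $\lambda\ge n^{-1/2}$,
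$$
Ee^{3s\zeta}\le\exp\left(\frac{Cs}{\sqrt n}+\frac{Cs^2}n\right)\le e^{C\eta}.
$$
Together with (\ref{smallgamma}) this proves the upper bound.

Suppose now that $\eta\le c$. The second inequality in (\ref{MP}) gives $\tilde E|F|^4\le C\eta^2$. By Markov's inequality for twelfth moments, the event $\max_j|x_j|>1/4$ has tilted probability at most $Cn\lambda^6\le C\eta^2$. On this event $|W(x)-1|\le1+e^{\re F}$, and off it $|W(x)-1|\le|F|(1+e^{\re F})$. So (\ref{F}) and the Cauchy--Schwarz inequality give $\tilde E|W(x)-1|^2\le C\eta$, and likewise for $y$. By (\ref{Z}), the real part of (\ref{tilt}) is then at least
$$
(1-C\sqrt\eta)e^{\tau^2s/2}\ge(1-C\sqrt\eta)e^{s/2}\left(1-s|1-\Gamma/n|\right).
$$
As $sE|1-\Gamma/n|\le C\eta$ and $P(\tau>2)\le e^{-n/8}\le\eta$, averaging over $\tau$ and using (\ref{smallgamma}) gives the lower bound.
\end{proof}

\subsection{Rows taken in random order}
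\begin{lemma}\label{lem:upper}
For every law $\nu$ on $\LS$, the matrices $G_d$ of Section \ref{sec:main} satisfy
$$
\sum_{d=1}^nE\log\per G_d\le b+D(\nu)+Cn^{9/10}\log^2n.
$$
\end{lemma}

\begin{proof}
First let $d>n^{1/5}$, and fix the square. The matrix Bernstein inequality \cite{tro} states that a sum of independent centered $n\times n$ matrices $X_i$, with $\|X_i\|\le1$ and $\sum_iE\|X_i\|^2\le v$, has norm at least $t$ with probability at most $2n\exp(-t^2/(2v+2t/3))$. Let $\xi_i$ be independent Bernoulli variables with mean $d/n$, and apply this inequality with $v=d$ and $t=4\sqrt{d\log n}$ to
$$
\sum_i\xi_i(R_i-J)=\sum_i(\xi_i-d/n)(R_i-J).
$$
The resulting bound is at most $2n^{-5}$. The event $\sum_i\xi_i=d$ has probability at least $1/(n+1)$, and conditionally on it the sum is distributed as $G_d-dJ$. Therefore $\|G_d/d-J\|\le4\sqrt{(\log n)/d}$ except with probability $n^{-3}$. On the exceptional event use $\log\per G_d\le n\log n$. By Lemma \ref{lem:per} and (\ref{bd}),
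$$
E\log\per G_d\le b_d+Cn\left(\frac{\log n}d\right)^{3/2}.
$$
The sum of these errors over $d>n^{1/5}$ is at most $Cn^{9/10}\log^2n$.

Now let $d\le n^{1/5}$. We begin with a first moment calculation of the kind in \cite{sv}. If $\Pi_1,\ldots,\Pi_d$ are independent uniform permutation matrices, then
$$
E\per(\Pi_1+\cdots+\Pi_d)=n!\sum_{m_1+\cdots+m_d=n}\frac{n!}{m_1!\cdots m_d!}\prod_{i=1}^d\frac{(n-m_i)!}{n!}.
$$
There are at most $(n+1)^d$ terms. With $\alpha_i=m_i/n$, the logarithm of each, including the leading factor, is
$$
n\sum_i\left((1-\alpha_i)\log(1-\alpha_i)-\alpha_i\log\alpha_i\right)+O(d\log n).
$$
Where the main term attains its maximum over the simplex, all nonzero $\alpha_i$ have the same value of $\alpha_i(1-\alpha_i)$. So either two of them add up to one, and the maximum is zero, or they are all equal, and the maximum is $\beta_l$ for some $l\le d$. Since $0=\beta_1=\beta_2\le\beta_3\le\cdots$,
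\begin{equation}\label{moment}
\log E\per(\Pi_1+\cdots+\Pi_d)\le\beta_d+Cd\log n.
\end{equation}

For $1\le k\le n$ let $T_k$ be the average, over all sets of $k$ rows, of the relative entropy of their joint law under $\nu$ with respect to $k$ independent uniform permutations. By (\ref{gibbs}) and (\ref{moment}),
\begin{equation}\label{smalld}
E\log\per G_d\le b_d+Cd\log n+T_d.
\end{equation}
Han's inequality \cite{han} states that the average entropy of $k$ out of $n$ random variables, divided by $k$, is nonincreasing in $k$. Hence $T_d\le(d/k)T_k$ for $k=\lceil\sqrt n\rceil$. By (\ref{SB}), any $k$ rows have at most $\prod_{l\le n-k}(l!)^{n/l}$ completions, while $H(\nu)=\log|\LS|-D(\nu)\ge\sum_l\beta_l-D(\nu)$. Using $\log l!\le l\log l-l+1+\log l$, we find
\begin{eqnarray*}
T_k&\le&D(\nu)+\sum_{l>n-k}(\log n!-\beta_l)+\sum_{l\le n-k}\left(\frac nl\log l!-\beta_l\right)\\
&\le&D(\nu)+\sum_{l>n-k}\left(1+\log n+n\log\frac nl\right)+\sum_{l\le n}\frac nl(1+\log l)\ \le\ D(\nu)+Cn\log^2n.
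\end{eqnarray*}
As $\sum_{d\le n^{1/5}}d/k\le n^{-1/10}$, summing (\ref{smalld}) over $d\le n^{1/5}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Delta}]
By (\ref{chain}) and Lemma \ref{lem:upper},
\begin{equation}\label{Deltacount}
0\le\Delta\le b-\log|\LS|+Cn^{9/10}\log^2n,
\end{equation}
so we need a lower bound on $|\LS|$. Let $\rho$ be the law of the square obtained by choosing $R_1,\ldots,R_n$ in turn, each uniformly among the rows compatible with the earlier ones. With $G'_d=\sum_{i>n-d}R_i$, (\ref{SB}) gives
\begin{equation}\label{greedy}
\log|\LS|\ge H(\rho)=\sum_{d=1}^nE_\rho\log\per G'_d\ge\sum_{d=1}^n\beta_d\ge b-Cn\log n.
\end{equation}
Combining (\ref{Deltacount}) and (\ref{greedy}), both $\Delta$ and $D(\rho)$ are at most $Cn\log n$. This preliminary bound is enough to show that $G'_d$ has a large spectral gap under $\rho$, which we then use to improve (\ref{greedy}).

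Fix $d$, unit vectors $u$ and $v$, and $t>0$. Let $\theta_{ijk}=tu_jv_k$ if $i>n-d$ and $|tu_jv_k|\le c$, and $\theta_{ijk}=0$ otherwise. Then $|\theta|^2/n\le t^2$. The entries of $G'_d-dJ$ lie in $[-1,1]$, and the discarded values $|tu_jv_k|$ sum over $j,k$ to at most $t^2/c$. So for $L$ uniform, Lemma \ref{lem:laplace} gives
$$
\log E\exp\left(t\,u^T(G'_d-dJ)v\right)\le Ct^2+Cn\log n.
$$
The operator norm is at most twice the maximum of the bilinear form over a $1/4$-net of the sphere, and such a net can be chosen with at most $9^n$ points. A union bound and (\ref{gibbs}), with $t=\sqrt{n\log n}$, now yield
$$
E_\rho\|G'_d-dJ\|\le C\sqrt{n\log n}.
$$

Let $d\ge n^{15/16}$. By Markov's inequality, $\|G'_d/d-J\|\le n^{-3/8}$ except with probability $Cn^{-1/16}\sqrt{\log n}$. When this holds, Lemma \ref{lem:per} with $\eta=n^{-1/8}$ and (\ref{bd}) give $\log\per G'_d\ge b_d-Cn^{-1/16}$. When it fails, and for all $d<n^{15/16}$, use $\log\per G'_d\ge\beta_d\ge b_d-C\log n$. Substituting in (\ref{greedy}),
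\begin{equation}\label{lower}
\log|\LS|\ge b-Cn^{15/16}\log^{3/2}n.
\end{equation}
Since $15/16<19/20$, the proposition follows from (\ref{Deltacount}).
\end{proof}

\section{Applications}\label{sec:app}
\subsection{Boxes and discrepancy}
Let $a$ be the indicator of a nonempty box $I_1\times I_2\times I_3$, so that $Y$ is the count in part (i) of Theorem \ref{thm:app}, and put $s=\sqrt{|I_1||I_2||I_3|}$. By (\ref{var}),
$$
\mu=\frac{s^2}n\quad\mbox{and}\quad\sigma^2=\frac{n}{(n-1)^2}\prod_{l=1}^3|I_l|\left(1-\frac{|I_l|}n\right)\le4\mu.
$$
In particular, if the ratios $|I_l|/n$ stay away from 0 and 1, then (\ref{a}) holds with $A$ bounded and $B$ of order $1/n$.

\begin{proof}[Proof of Theorem \ref{thm:app}(i)]
Let $K$ be a large constant. Boxes with $\sigma=0$ may be ignored. If $s\ge n$, then (\ref{b}) gives
$$
P(|Y-\mu|\ge Ks)\le2\exp\left(Cn^{19/20}-\frac{cK^2s^2}{s^2/n+Ks}\right)\le16^{-n},
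$$
and there are at most $8^n$ boxes.

If $s<n$ then $\mu\le s$, so only an upper bound on $Y$ is needed. Any two coordinates of an entry of $L$ determine the third, so $Y\le s^2/\max_l|I_l|$. We may therefore assume that all sides are at most $s$. The number of such boxes with $\lceil s\rceil=m$ is at most $(en/m)^{3m}$, and for each of them (\ref{c}) gives
$$
P(Y\ge Km)\le\left(\frac{Cm}{Kn}\right)^{Km/C}\le\left(\frac m{en}\right)^{4m}.
$$
Finally, $\sum_{m=1}^n(m/(en))^m=O(1/n)$.
\end{proof}

It follows that, with high probability, every box containing no entry of $L$ has volume $O(n^2)$, as was also predicted in \cite{ll}.

\subsection{The cycle structure of two rows}
Proposition \ref{prop:Delta} implies that, in a uniform Latin square, some early row is nearly a uniform matching given the rows before it. We first find the cycle structure of such a matching.

\begin{lemma}\label{lem:cycles}
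Let $G$ be an $n\times n$ zero-one matrix with ones on the diagonal and at most $\epsilon^3n$ zeros in each line, where $0<\epsilon\le c$. If $\phi$ has law $U_G$, then its cycle type is within $C\epsilon\log n$ in total variation of that of a uniform permutation.
\end{lemma}

\begin{proof}
Write $\phi$ in cycle notation as a word $v_1\cdots v_n$, starting each cycle at a uniformly chosen unused letter. Let $\xi_m$ indicate that a cycle ends at position $n-m+1$. The sequence $\xi$ determines the cycle type, and for a uniform permutation the $\xi_m$ are independent with means $1/m$. By coupling one term at a time, it suffices to show that
\begin{equation}\label{hazard}
P(\xi_m=1|\xi_{m+1},\ldots,\xi_n)=(1+O(\epsilon))/m.
\end{equation}

Given $\xi$, the word is uniform among those compatible with $G$. Given also the letters in at most $n/10$ positions, any other position $i$ holds any particular letter $v$ with probability at most $2/n$. Indeed, if $v_i=v$, exchange it with the letter in another unconditioned position $i'$ which is not a neighbor of $i$ in its cycle. This creates at most four new arcs, and loops are always allowed, so at least $9n/10-3-4\epsilon^3n\ge n/2$ choices of $i'$ give a compatible word. The new word determines $i'$ as the position of $v$, and so determines the old word.

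Suppose the word has been revealed up to $v_{n-m+1}$, but not yet the image of this letter. The rest of $\phi$ is the random matching of an $m\times m$ submatrix of $G$. Its rows are $v_{n-m+1}$ and the unused letters, and its columns are the first letter of the current cycle and the unused letters. Let ${\cal E}$ be the event that the entry which would close the cycle equals one, and that every line of the submatrix has fewer than $\epsilon m$ zeros. With $t=\lceil\epsilon m\rceil$, the preceding paragraph gives
\begin{equation}\label{bad}
P({\cal E}^c|\xi)\le2\epsilon^3+2m\binom mt(2\epsilon^3)^t\le2\epsilon^3+\frac{2t}\epsilon(2e\epsilon^2)^t\le C\epsilon.
\end{equation}

On ${\cal E}$ the cycle closes with conditional probability $(1+O(\epsilon))/m$. This is clear if $\epsilon m\le1$, when there are no zeros. Otherwise, any two of the minors along row $v_{n-m+1}$ differ in one column, so by Lemma \ref{lem:line} their permanents agree up to a factor $1+O(\epsilon)$. Hence, conditionally on $\xi_{m+1},\ldots,\xi_n$,
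$$
P(\xi_m=1,{\cal E})=\frac{1+O(\epsilon)}mP({\cal E}).
$$
Since (\ref{bad}) holds given the whole of $\xi$, the left side is $(1+O(\epsilon))P(\xi_m=1)$, and $P({\cal E})=1+O(\epsilon)$. This proves (\ref{hazard}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}(ii)]
For $\nu$ uniform the rows are exchangeable, so $\kappa_k(\nu)$ may be computed with the rows in their natural order. By (\ref{Delta}) and Proposition \ref{prop:Delta}, there is a $k$ with $2\le k\le n^{49/50}$ and $\kappa_k(\nu)\le Cn^{-3/100}$. By Pinsker's inequality, resampling $R_k$ uniformly among the rows compatible with $R_1,\ldots,R_{k-1}$ changes the law of the first $k$ rows by at most $Cn^{-3/200}$ in total variation.

Fix the first $k-1$ rows, relabel the columns so that $R_{k-1}$ is the identity, and let $G=nJ-\sum_{i\le k-2}R_i$. The resampled row has law $U_G$ conditioned on having no fixed point. Lemma \ref{lem:cycles} applies to $G$ with $\epsilon=n^{-1/150}$. Having no fixed point is a property of the cycle type, with probability at least $1/3$ for a uniform permutation, so conditioning on it increases the distance by at most a constant factor.

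Thus the cycle type of $L(k-1,j)\mapsto L(k,j)$ is within $Cn^{-1/150}\log n$ of that of a uniform derangement. By exchangeability the same is true for the first two rows. Both laws on permutations are invariant under conjugation, so their distance equals that between their cycle types.
\end{proof}

\subsection{The number of Latin squares}
\begin{proof}[Proof of Theorem \ref{thm:app}(iii)]
By (\ref{Deltacount}) and (\ref{lower}), $\log|\LS|=b+O(n^{19/20})$. Writing $\beta_d/n=(d-1)\log(d-1)-d\log d+2\log d$, the sum over $d$ telescopes, and Stirling's formula gives
$$
b=n(2\log n!-n\log n)+\frac n2\log\frac{2\pi n}e=n^2\log n-2n^2+\frac{3n}2\log(2\pi n)-\frac n2+O(1).
$$
\end{proof}

\begin{thebibliography}{99}
\bibitem{am}\textsc{Allsop, J.} and \textsc{Morris, P.} (2026). Universal probability bounds for partial Latin squares and Latin rectangles, preprint.

\bibitem{aw}\textsc{Allsop, J.} and \textsc{Wanless, I.M.} (2025). Subsquares in random Latin rectangles, \textit{Combinatorica}, \textbf{45}.

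\bibitem{ab}\textsc{Arratia, R.} and \textsc{Baxendale, P.} (2015). Bounded size bias coupling: a Gamma function bound, and universal Dickman-function behavior, \textit{Probab. Th. Rel. Fields}, \textbf{162}, 411-429.

\bibitem{bar}\textsc{Barvinok, A.} (2016). Computing the permanent of (some) complex matrices, \textit{Found. Comput. Math.}, \textbf{16}, 329-342.

\bibitem{bre}\textsc{Br\`egman, L.M.} (1973). Some properties of nonnegative matrices and their permanents, \textit{Soviet Math. Dokl.}, \textbf{14}, 945-949.

\bibitem{cgw}\textsc{Cavenagh, N.J.}, \textsc{Greenhill, C.} and \textsc{Wanless, I.M.} (2008). The cycle structure of two rows in a random Latin square, \textit{Random Structures Algorithms}, \textbf{33}, 286-309.

\bibitem{cha}\textsc{Chatterjee, S.} (2007). Stein's method for concentration inequalities, \textit{Probab. Th. Rel. Fields}, \textbf{138}, 305-321.

\bibitem{cgj}\textsc{Cook, N.}, \textsc{Goldstein, L.} and \textsc{Johnson, T.} (2018). Size biased couplings and the spectral gap for random regular graphs, \textit{Ann. Probab.}, \textbf{46}, 72-125.

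\bibitem{dkks}\textsc{Divoux, A.}, \textsc{Kelly, T.}, \textsc{Kennedy, C.} and \textsc{Sidhu, J.} (2023). Subsquares in random Latin squares and rectangles, preprint.

\bibitem{gg}\textsc{Ghosh, S.} and \textsc{Goldstein, L.} (2011). Concentration of measures via size biased couplings, \textit{Probab. Th. Rel. Fields}, \textbf{149}, 271-278.

\bibitem{golrinott}\textsc{Goldstein, L.} and \textsc{Rinott, Y.} (1996). Multivariate normal approximations by Stein's method and size bias couplings, \textit{J. Appl. Probab.}, \textbf{33}, 1-17.

\bibitem{han}\textsc{Han, T.S.} (1978). Nonnegative entropy measures of multivariate symmetric correlations, \textit{Inform. and Control}, \textbf{36}, 133-156.

\bibitem{hnw}\textsc{Han, Y.} and \textsc{Niles-Weed, J.} (2024). Approximate independence of permutation mixtures, preprint.

\bibitem{jm}\textsc{Jacobson, M.T.} and \textsc{Matthews, P.} (1996). Generating uniformly distributed random Latin squares, \textit{J. Combin. Des.}, \textbf{4}, 405-437.

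\bibitem{kps}\textsc{Kwan, M.}, \textsc{Petrova, K.} and \textsc{Sawhney, M.} (2025). Parities in random Latin squares, preprint.

\bibitem{kss}\textsc{Kwan, M.}, \textsc{Sah, A.} and \textsc{Sawhney, M.} (2022). Large deviations in random Latin squares, \textit{Bull. London Math. Soc.}, \textbf{54}, 1420-1438.

\bibitem{ks}\textsc{Kwan, M.} and \textsc{Sudakov, B.} (2018). Intercalates and discrepancy in random Latin squares, \textit{Random Structures Algorithms}, \textbf{52}, 181-196.

\bibitem{ll}\textsc{Linial, N.} and \textsc{Luria, Z.} (2016). Discrepancy of high-dimensional permutations, \textit{Discrete Analysis}, 2016:11.

\bibitem{vlw}\textsc{van Lint, J.H.} and \textsc{Wilson, R.M.} (2001). A Course in Combinatorics, second edition, Cambridge University Press.

\bibitem{mcc}\textsc{McCullagh, P.} (2014). An asymptotic approximation for the permanent of a doubly stochastic matrix, \textit{J. Stat. Comput. Simul.}, \textbf{84}, 404-414.

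\bibitem{mw}\textsc{McKay, B.D.} and \textsc{Wanless, I.M.} (1999). Most Latin squares have many subsquares, \textit{J. Combin. Theory Ser. A}, \textbf{86}, 323-347.

\bibitem{pis}\textsc{Pisier, G.} (1986). Probabilistic methods in the geometry of Banach spaces, \textit{Lecture Notes in Math.}, \textbf{1206}, Springer, 167-241.

\bibitem{sch}\textsc{Schrijver, A.} (1998). Counting 1-factors in regular bipartite graphs, \textit{J. Combin. Theory Ser. B}, \textbf{72}, 122-135.

\bibitem{sv}\textsc{Schrijver, A.} and \textsc{Valiant, W.G.} (1980). On lower bounds for permanents, \textit{Indag. Math.}, \textbf{42}, 425-427.

\bibitem{tim}\textsc{Timashev, A.N.} (2002). On permanents of random doubly stochastic matrices and asymptotic estimates of the numbers of Latin rectangles and Latin squares, \textit{Discrete Math. Appl.}, \textbf{12}, 431-452.

\bibitem{tro}\textsc{Tropp, J.A.} (2012). User-friendly tail bounds for sums of random matrices, \textit{Found. Comput. Math.}, \textbf{12}, 389-434.
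\end{thebibliography}
\end{document}
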